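\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=22cm]{geometry}
\usepackage{titlesec}
\usepackage{hyperref}

\titleformat{\subsection}[runin]{\normalfont\normalsize\bfseries}{\thesubsection}{1em}{}[.]
\titleformat{\subsubsection}[runin]{\normalfont\normalsize\itshape}{\thesubsubsection}{1em}{}[.]

\newtheorem{KeyTheorem}{Theorem}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\newtheorem{MainLemma}[MainTheorem]{Lemma}
\newtheorem{MainCorollary}[MainTheorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{retlem}[thm]{Return Lemma}
\newtheorem{canlem}[thm]{Cancellation Lemma}
\newtheorem{intlem}[thm]{Interpolation Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
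\newcommand{\B}{\mathbb B}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Mod}{mod}

\title{Quadratic differentials and a short proof of\\ Douady's conjecture for polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Dudko, Luo and Zhang that an irrationally neutral fixed point of a polynomial is linearizable only if its rotation number is Brjuno. The proof uses neither renormalization nor parameter spaces. It combines Thurston's contraction inequality for quadratic differentials with the fact that the $q$-th iterate of a degree $d$ polynomial has at most $(d-1)q$ critical values. It also bounds the conformal radius of the Siegel disk with the exponent $1/(d-1)$ conjectured in~\cite{BC11}.
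\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
If the rotation number of a Siegel disk is very close to $p/q$, then $f^q$ is very close to the identity inside the disk. To rule out a Siegel disk, one has to limit how close it can be. For a polynomial of degree $d$, Cremer's classical argument does this through the degree $d^q$ of $f^q$, which is far too large to detect the Brjuno condition. We use the number of \emph{critical values} of $f^q$, which grows only linearly in $q$.

The resulting estimate is Lemma~\ref{main:A}. It forces the pullbacks of a large disk to shrink around the fixed point at a definite rate (Theorem~\ref{main:B}). Each best approximation of the rotation number then contributes its term of the Brjuno sum (Theorem~\ref{main:C}).

We recall the problem in~\S\ref{ss:history}, fix notation in~\S\ref{ss:notation}, and state the estimates in~\S\ref{ss:returns} and~\S\ref{ss:size}. The proof is outlined in~\S\ref{ss:outline}, and its sources are listed in~\S\ref{ss:discussion}.

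\subsection{Local linearization: the theorem and its history}\label{ss:history}
Let $p_n/q_n$, $n\ge0$, be the continued fraction convergents of an irrational $\theta$, with $q_0=1$. The number $\theta$ is \emph{Brjuno} if
\[
\B(\theta):=\sum_{n\ge0}\frac{\log q_{n+1}}{q_n}<\infty .
\]
Brjuno~\cite{Br} and R\"ussmann~\cite{Ru} proved that every holomorphic germ $e^{2\pi i\theta}z+O(z^2)$ with $\theta$ Brjuno is linearizable. Douady~\cite{Do} conjectured the converse for polynomials. This is now a theorem.

\begin{KeyTheorem}[Dudko--Luo--Zhang~\cite{DLZ}, using Buff--Ch\'eritat--Roesch~\cite{BCR}]\label{thm:key}
Let $f$ be a polynomial of degree at least $2$ with $f(0)=0$ and $f'(0)=e^{2\pi i\theta}$, where $\theta$ is irrational. Then $f$ is linearizable at $0$ if and only if $\B(\theta)<\infty$.
\end{KeyTheorem}

Yoccoz~\cite{Yo} settled the quadratic case. In higher degree, P\'erez-Marco~\cite{PM} treated generic polynomials, while Buff and Ch\'eritat~\cite{BC11} and Geyer~\cite{Ge} treated polynomials with few infinite critical orbits.

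The known proof of the general case has two parts. In~\cite{BCR}, the problem is reduced to Zakeri polynomials, whose critical points all lie on the boundary of a bounded-type Siegel disk. In~\cite{DLZ}, the pseudo-Siegel bounds of Dudko and Lyubich~\cite{DL} are extended to these polynomials, and small cycles are located by means of towers of sector renormalizations. The proof below is independent of both parts.

\subsection{Notation and definitions}\label{ss:notation}
We write
\begin{itemize}
\item $\D_r=\{|z|<r\}$ and $\D=\D_1$;
\item $X\preceq Y$ if $X\le CY$ for an \emph{absolute} constant $C$;
\item $\rad W$ for the conformal radius at $0$ of a simply connected domain $W\ni0$, and $\rad E=\rad(\operatorname{int}E)$ for a closed Jordan disk $E$ \emph{around $0$}, that is, with $0\in\operatorname{int}E$;
\item $Z_f$ for the Siegel disk of a polynomial $f$ at $0$, and $\rho_f=\rad Z_f$, with $\rho_f=0$ if $f$ is not linearizable at $0$.
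\end{itemize}

We work with polynomial-like restrictions~\cite{DH85}, normalized as follows. For an integer $\nu\ge1$ and a real $L\ge2$, let $\F(\nu,L)$ be the class of proper holomorphic maps $f\colon U\to\D$ such that
\begin{itemize}
\item $U$ is a simply connected domain with $0\in U\subset\D_{1/2}$;
\item $f(0)=0$, and $\lambda:=f'(0)$ has modulus $1$;
\item $|f'|\le L$ on $U$, and $f$ has at most $\nu$ critical values.
\end{itemize}
For $f\in\F(\nu,L)$ and $m\ge0$, put $U_m=f^{-m}(\D)$. The \emph{pullback disk} $\Omega_m$ is the component of $U_m$ containing $0$. It is simply connected (see~\S\ref{ss:pullback}), and we set
\[
\rho_m=\rad\Omega_m,\qquad\text{so that}\qquad 1=\rho_0\ge\rho_1\ge\rho_2\ge\cdots .
\]
A holomorphic map $g$ is \emph{$\eta$-close to the identity} on a closed Jordan disk $E$ around $0$ if
\[
|g(z)-z|\le\eta\rad E\quad\text{and}\quad|g'(z)-1|\le\eta\qquad\text{for all }z\in E.
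\]

\subsection{Returns close to the identity}\label{ss:returns}
The main estimate says that a disk on which $f^q$ is $\eta$-close to the identity is smaller than the earlier pullback disks by a factor of about $\eta^{1/(\nu q)}$.

\begin{MainLemma}\label{main:A}
Let $f\in\F(\nu,L)$, let $0\le m<q$ be integers, and put $N=\nu q$. If $f^q$ is $\eta$-close to the identity on a closed Jordan disk $E\subset\Omega_q$ around $0$, then
\[
\Big(\frac{\rad E}{\rho_m}\Big)^{N}\preceq N^4L^{2m}\,\eta .
\]
\end{MainLemma}

The Schwarz Lemma supplies such a disk $E$ whenever $\lambda^q$ is close to $1$ and the radii $\rho_k$ decrease slowly. So the radii cannot decrease too slowly.

\begin{MainTheorem}\label{main:B}
Let $f\in\F(\nu,L)$. For all integers $0\le m<q$ and $M\ge0$,
\[
\Big(\frac{\rho_{m+Mq}}{\rho_m}\Big)^{\nu q}\preceq(\nu q)^{10}L^{2m}\max\Big\{|\lambda^q-1|,\ \frac1{M+1}\Big\}.
\]
\end{MainTheorem}

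When $\lambda^q=1$, this gives $\rho_{Mq}=O(M^{-1/(\nu q)})$. One can therefore read Theorem~\ref{main:B} as a quantitative form of Fatou's bound $\nu q$ on the number of attracting petals.

\subsection{The size of Siegel disks}\label{ss:size}
Applying Theorem~\ref{main:B} with $q=q_0,q_1,\dots$ gives the following bound. It was proposed in~\cite[Conjecture~1.23]{BC11}, and is called Buff's conjecture in~\cite{BCR}.

\begin{MainTheorem}\label{main:C}
For every $d\ge2$ there is a constant $C_d$ such that every degree $d$ polynomial $f$ as in Theorem~\ref{thm:key} satisfies
\[
\rho_f\le C_d\,e^{-\B(\theta)/(d-1)}\dist(0,\Crit f).
\]
Here $\Crit f$ is the set of critical points of $f$ in $\C$, and $e^{-\infty}=0$.
\end{MainTheorem}

\begin{proof}[Proof of Theorem~\ref{thm:key} from Theorem~\ref{main:C}]
If $\B(\theta)=\infty$, then $\rho_f=0$ by Theorem~\ref{main:C}. If $\B(\theta)<\infty$, then $f$ is linearizable by the Brjuno--R\"ussmann theorem.
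\end{proof}

The quantitative form of Theorem~\ref{thm:key} in~\cite[\S1.6]{DLZ} is a two-sided comparison for Zakeri polynomials. These are monic and have connected Julia sets, so it is contained in the next statement.

\begin{MainCorollary}\label{main:D}
For every $d\ge2$ there is $K_d>1$ such that every monic degree $d$ polynomial $f$ as in Theorem~\ref{thm:key} with connected Julia set satisfies
\[
K_d^{-1}\,\B(\theta)\le-\log\rho_f\le K_d\,\B(\theta).
\]
\end{MainCorollary}

\subsection{Outline of the paper}\label{ss:outline}
In~\S\ref{s:prep} we find the disks on which $g=f^q$ is close to the identity.

Lemma~\ref{main:A} is proved in~\S\ref{s:qd}. We consider quadratic differentials $\varphi$ with $N+1$ simple poles in $E$. Pushing $\varphi$ forward by $g$ barely moves these poles, but creates new ones at the critical values of $g$. There are at most $N$ critical values, so for some $\varphi\neq0$ the new poles cancel. This $\varphi$ is almost invariant, and hence has almost no mass on the set of points that escape within $q$ steps. On the other hand, a residue of $\varphi$ can be recovered from that set at the cost of a factor of about $(\rho_m/\rad E)^N$. Comparing the two statements proves the lemma.

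In~\S\ref{s:brjuno} we deduce Theorems~\ref{main:B} and~\ref{main:C} and Corollary~\ref{main:D}. The appendices prove two standard facts of function theory.

\subsection{Discussion}\label{ss:discussion}
\subsubsection{Sources of the ideas}
The contraction inequality for quadratic differentials is Thurston's; see~\cite{DH93}. The closest earlier argument is Epstein's proof of the Fatou--Shishikura inequality~\cite{Ep}, which plays this contraction against a dimension count involving critical values. Buff and Epstein~\cite{BE} used it quantitatively at parabolic points. The action of the push-forward on Cauchy kernels appears in work of Levin, Sodin and Yuditskii~\cite{LSY}, Tsujii~\cite{Ts}, Levin~\cite{Le} and Makienko~\cite{Ma}. What we add is to apply these tools to a high iterate, with poles at freely chosen points rather than along cycles or critical orbits.

The plan of obtaining the Brjuno sum by telescoping the conformal radii of nested domains is due to Ch\'eritat~\cite{Ch} and Buff and Ch\'eritat~\cite{BC04} in the quadratic case. They obtain their domains by removing periodic cycles. The use of Fekete points in Appendix~\ref{a:interp} is classical.

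\subsubsection{Scope}
The paper~\cite{DLZ} also establishes pseudo-Siegel bounds, Mother Hedgehogs and a renormalization attractor for Zakeri polynomials. We bypass these results and do not reprove them. Our argument needs the escaping region $\D\setminus U$, so it does not cover general rational maps.

\section{Preparation: pullback disks and returns}\label{s:prep}
Fix $f\in\F(\nu,L)$. We first list the elementary properties of the pullback disks. We then show that $f^q$ is close to the identity on most of $\Omega_{k+q}$, provided that $\lambda^q$ and $\rho_{k+q}/\rho_k$ are close to $1$.

\subsection{Pullback disks}\label{ss:pullback}
We have $\D=U_0\supset U_1\supset\cdots$, with $U_1=U\subset\D_{1/2}$. The map $f^m\colon U_m\to\D$ and its restriction to $\Omega_m$ are proper, and $|(f^m)'|\le L^m$. Every critical value of $f^m$ has the form $f^j(v)$, where $0\le j<m$ and $v$ is a critical value of $f$. Hence
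\begin{equation}\label{eq:count}
f^m\colon U_m\to\D\quad\text{has at most $\nu m$ critical values.}
\end{equation}
By connectedness, $\Omega_{k+q}$ and $f^q(\Omega_{k+q})$ are both contained in $\Omega_k$.

The domains $\Omega_m$ are simply connected, by induction on $m$. Indeed, a Jordan curve $\gamma\subset\Omega_{m+1}$ bounds a disk $W\Subset U$. Since $f(\gamma)$ lies in the simply connected domain $\Omega_m$, the argument principle gives $f(W)\subset\Omega_m$, and so $W\subset\Omega_{m+1}$. Let $\phi_m\colon\D\to\Omega_m$ be the Riemann map with $\phi_m(0)=0$ and $\phi_m'(0)=\rho_m$.

\subsection{Return Lemma}
We use the following form of the Schwarz Lemma. If $h\colon\D\to\D$ is holomorphic and $h(0)=0$, then
\begin{equation}\label{eq:schwarz}
|h(w)-w|\le\frac{2\,|1-h'(0)|}{1-|w|}.
\end{equation}
Indeed, $p(w)=1-h(w)/w$ has nonnegative real part. It can therefore be written as $p=(p(0)+\overline{p(0)}\,\omega)/(1-\omega)$ with $|\omega(w)|\le|w|$.

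\begin{retlem}\label{lem:return}
Let $k\ge0$, $q\ge1$ and $0<\delta\le1/4$. Put $t=\rho_{k+q}/\rho_k$, and suppose that
\[
\varepsilon:=|\lambda^q-1|+(1-t)\le1/2.
\]
Then $f^q$ is $64\varepsilon\delta^{-6}$-close to the identity on $E=\phi_{k+q}(\overline\D_{1-2\delta})$.
\end{retlem}

\begin{proof}
The self-maps
\[
h_0=\phi_k^{-1}\circ\phi_{k+q},\qquad h_1=\phi_k^{-1}\circ f^q\circ\phi_{k+q}
\]
of $\D$ fix $0$. Their derivatives there are $t$ and $\lambda^qt$, both within $\varepsilon$ of $1$. They map $\overline\D_{1-\delta}$ into itself, and $|h_1-h_0|\le4\varepsilon/\delta$ on this disk by~\eqref{eq:schwarz}. On the same disk, $|\phi_k'|\le2\rho_k\delta^{-3}$ by the Koebe Distortion Theorem. Consider
\[
G=f^q\circ\phi_{k+q}-\phi_{k+q}=\phi_k\circ h_1-\phi_k\circ h_0 .
\]
These bounds and the Cauchy estimate give
\[
|G|\le8\rho_k\varepsilon\delta^{-4}\ \text{ on }\overline\D_{1-\delta},\qquad
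|G'|\le8\rho_k\varepsilon\delta^{-5}\ \text{ on }\overline\D_{1-2\delta}.
\]
Since $t\ge1/2$, we have $\rad E=(1-2\delta)t\rho_k\ge\rho_k/4$. Thus $|f^q(z)-z|\le32\varepsilon\delta^{-4}\rad E$ on $E$. By Koebe again, $|\phi_{k+q}'|\ge\rho_{k+q}\delta/4\ge\rho_k\delta/8$ on $\overline\D_{1-2\delta}$. Dividing $G'$ by $\phi_{k+q}'$ gives $|(f^q)'-1|\le64\varepsilon\delta^{-6}$ on $E$.
\end{proof}

\section{Almost invariant quadratic differentials}\label{s:qd}
In this section we prove Lemma~\ref{main:A}. The contraction inequality is recalled in~\S\ref{ss:push}, the differential is constructed in~\S\ref{ss:cancel}, and its escaping mass is estimated from both sides in~\S\ref{ss:proofA}.

\subsection{Push-forward}\label{ss:push}
We identify a quadratic differential $\varphi(z)\,dz^2$ with the function $\varphi$. Integrals are taken with respect to area, and
\[
\|\varphi\|=\int_\D|\varphi|,\qquad e_a(z)=\frac1{z-a}.
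\]
Let $W\subset\D_{1/2}$ be open, not necessarily connected, and let $g\colon W\to\D$ be proper and holomorphic. The \emph{push-forward} of $\varphi\in L^1(\D)$ is
\[
(g_*\varphi)(w)=\sum_{g(z)=w}\frac{\varphi(z)}{g'(z)^2}.
\]
The triangle inequality and the change of variables $w=g(z)$ give
\begin{equation}\label{eq:contract}
\|g_*\varphi\|\le\int_W|\varphi| .
\end{equation}
Consequently,
\begin{equation}\label{eq:escape}
\int_{\D\setminus W}|\varphi|\le\|\varphi\|-\|g_*\varphi\|\le\|\varphi-g_*\varphi\| .
\end{equation}

\subsection{Cancellation Lemma}\label{ss:cancel}
This is where the number of critical values enters.

\begin{canlem}\label{lem:cancel}
Suppose that $g\colon W\to\D$ as above has at most $N$ critical values. Let $z_0,\dots,z_N\in W$ be distinct non-critical points. Then there are $a_0,\dots,a_N\in\C$ with $\max|a_j|=1$, and an integrable holomorphic function $h$ on $\D$, such that $\varphi=h+\sum_ja_je_{z_j}$ satisfies
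\begin{equation}\label{eq:cancel}
\varphi-g_*\varphi=\sum_{j=0}^Na_j\Big(e_{z_j}-\frac{e_{g(z_j)}}{g'(z_j)}\Big).
\end{equation}
\end{canlem}

\begin{proof}
Let $V$ be the set of critical values. Let $A\subset A_V$ be the Banach spaces of integrable holomorphic functions on $\D$ and on $\D\setminus V$. An integrable isolated singularity is at worst a simple pole, so $A$ has codimension $\#V$ in $A_V$.

By~\eqref{eq:contract}, $g_*$ maps $A$ into $A_V$. This operator is compact, by~\eqref{eq:contract} and because a bounded sequence in $A$ has a subsequence converging uniformly on $\D_{1/2}\supset W$. So $I-g_*\colon A\to A_V$ has the same Fredholm index as the inclusion $I$, namely $-\#V$. It is injective by~\eqref{eq:escape}. Hence its range has codimension $\#V\le N$.

Now put
\[
r_j=g_*e_{z_j}-\frac{e_{g(z_j)}}{g'(z_j)} .
\]
This function is integrable, and holomorphic outside $V\cup\{g(z_j)\}$. Suppose that $g(z_j)\notin V$. Then only the inverse branch through $z_j$ contributes a pole to $g_*e_{z_j}$ at $g(z_j)$. That pole is simple with residue $1/g'(z_j)$, so it cancels in $r_j$. Thus $r_j\in A_V$ in all cases.

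There are $N+1$ vectors $r_j$, so some nontrivial combination lies in the range of $I-g_*$:
\[
\sum_ja_jr_j=h-g_*h,\qquad h\in A.
\]
After scaling, $\max|a_j|=1$. Rearranging this identity gives~\eqref{eq:cancel}.
\end{proof}

\begin{rem}
For Theorem~\ref{thm:key} alone, linear algebra suffices. After rescaling, one can take $U$ to be the full preimage of $\D$ under the polynomial $f$. For $g=f^q$, the $r_j$ are then rational functions that vanish at $\infty$ and have only simple poles, located at the critical values of $g$ in $\C$. With $N=(d-1)q$ they are linearly dependent, and one can take $h=0$.
\end{rem}

\subsection{Proof of Lemma~\ref{main:A}}\label{ss:proofA}
Put
\[
g=f^q\colon U_q\to\D,\qquad\sigma=\frac{\rad E}{\rho_m},\qquad y=\frac{\eta}{\sigma^N}.
\]
Note that $\rad E\le\sigma\le1$. We must show that $1\preceq N^4L^{2m}y$, so we may assume $y\le1/2$. Then $\eta\le1/2$. Hence $g$ has no critical points in $E$, and
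\begin{equation}\label{eq:close}
|g(z)-z|\le y\sigma^{N+1},\qquad\Big|1-\frac1{g'(z)}\Big|\le2y\sigma^N\qquad\text{for }z\in E.
\end{equation}

Apply Interpolation Lemma~\ref{lem:interp} to $E\subset\Omega_m$. It gives distinct points $z_0,\dots,z_N\in E$ and holomorphic functions $b_j\colon\Omega_m\to\D$ with
\begin{equation}\label{eq:bj}
b_j(z_i)=0\ \text{ for }i\ne j,\qquad|b_j(z_j)|\ge\sigma^N.
\end{equation}
By~\eqref{eq:count}, Cancellation Lemma~\ref{lem:cancel} applies to $g$ and these points. Let $\varphi=h+\sum a_je_{z_j}$ be the differential it provides.

\paragraph{Step 1: the escaping mass is small.}
By~\eqref{eq:close} and Lemma~\ref{lem:kernel}, for every $j$,
\begin{align*}
\Big\|e_{z_j}-\frac{e_{g(z_j)}}{g'(z_j)}\Big\|
&\le\|e_{z_j}-e_{g(z_j)}\|+\Big|1-\frac1{g'(z_j)}\Big|\,\|e_{g(z_j)}\|\\
&\preceq N(y\sigma^{N+1})^{N/(N+1)}+y\sigma^N\ \preceq\ N\sqrt y\,\sigma^N .
\end{align*}
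So~\eqref{eq:escape} and~\eqref{eq:cancel} give
\begin{equation}\label{eq:upper}
\int_{\D\setminus U_q}|\varphi|\preceq N^2\sqrt y\,\sigma^N .
\end{equation}

\paragraph{Step 2: the escaping mass controls a residue.}
Fix once and for all a smooth function $\chi$, compactly supported in $\D$ and equal to $1$ on $\D_{1/2}$. Put $\chi_m=\chi\circ f^m$ on $\Omega_m$. This function has compact support in $\Omega_m$ because $f^m\colon\Omega_m\to\D$ is proper, and $|\bar\partial\chi_m|\preceq L^m$. Since $m<q$, we have $f^m(U_q)\subset U_1\subset\D_{1/2}$. Hence $\chi_m=1$ on the open set $\Omega_m\cap U_q$, which contains $E$.

Choose $j$ with $|a_j|=1$. By~\eqref{eq:bj}, the function $(z-z_j)\varphi(z)b_j(z)$ is holomorphic on $\Omega_m$ and equals $a_jb_j(z_j)$ at $z_j$. The Cauchy--Pompeiu formula for its product with $\chi_m$ reads
\[
a_jb_j(z_j)=-\frac1\pi\int_{\Omega_m}\varphi\,b_j\,\bar\partial\chi_m .
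\]
The integrand vanishes on $\Omega_m\cap U_q$, and $|b_j|\le1$. Therefore
\begin{equation}\label{eq:lower}
\sigma^N\preceq L^m\int_{\D\setminus U_q}|\varphi| .
\end{equation}

Together, \eqref{eq:upper} and~\eqref{eq:lower} give $1\preceq N^2L^m\sqrt y$. Squaring proves the lemma.\qed

\section{Decay of conformal radii and the Brjuno condition}\label{s:brjuno}
Lemma~\ref{main:A} and the Return Lemma give a recursive inequality for the radii, which we solve in~\S\ref{ss:proofB}. We sum over the convergents in~\S\ref{ss:sum} and return to polynomials in~\S\ref{ss:poly}.

\subsection{Proof of Theorem~\ref{main:B}}\label{ss:proofB}
Put
\[
N=\nu q,\qquad\alpha=|\lambda^q-1|,\qquad x_i=\Big(\frac{\rho_{m+iq}}{\rho_m}\Big)^N,
\]
so that $1=x_0\ge x_1\ge\cdots>0$. We claim that
\begin{equation}\label{eq:recursion}
x_{i+1}\le K\Big(\alpha+1-\frac{x_{i+1}}{x_i}\Big),\qquad K=CN^{10}L^{2m},
\end{equation}
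for an absolute constant $C\ge2$.

Let $k=m+iq$, and let $t$ and $\varepsilon$ be as in Return Lemma~\ref{lem:return}. Since $t\ge t^N=x_{i+1}/x_i$, it is enough to show $x_{i+1}\le K\varepsilon$. This is clear if $\varepsilon>1/2$. Otherwise, apply the Return Lemma with $\delta=1/(4N)$. It gives a disk $E\subset\Omega_{k+q}\subset\Omega_q$ on which $f^q$ is $\eta$-close to the identity, with $\eta\preceq N^6\varepsilon$. By Lemma~\ref{main:A},
\[
\frac{x_{i+1}}2\le\Big(1-\frac1{2N}\Big)^Nx_{i+1}=\Big(\frac{\rad E}{\rho_m}\Big)^N\preceq N^{10}L^{2m}\varepsilon .
\]
This proves~\eqref{eq:recursion}.

If $x_M\le2K\alpha$, we are done. Otherwise $K\alpha<x_{i+1}/2$ for all $i<M$. Then~\eqref{eq:recursion} gives $x_{i+1}\le2K(1-x_{i+1}/x_i)$, that is,
\[
\frac1{x_{i+1}}-\frac1{x_i}\ge\frac1{2K}.
\]
Summing over $i<M$, we obtain $1/x_M\ge1+M/(2K)\ge(M+1)/(2K)$.\qed

\subsection{Summation over the convergents}\label{ss:sum}
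We use the standard inequalities $|q_n\theta-p_n|<1/q_{n+1}$, $q_{n+1}\ge q_n$ and $q_{n+2}\ge2q_n$. They imply
\begin{equation}\label{eq:cf}
|e^{2\pi iq_n\theta}-1|\le\frac{2\pi}{q_{n+1}},\qquad
\sum_{n\ge k}\frac1{q_n}\le\frac4{q_k},\qquad
\sum_{n\ge0}\frac{\log q_n+\log(n+2)}{q_n}\preceq1 .
\end{equation}

\begin{thm}\label{thm:pl}
There is an absolute constant $C$ such that every $f\in\F(\nu,L)$ with irrational rotation number $\theta$ at $0$ satisfies
\[
\lim_{m\to\infty}\rho_m^{\,\nu}\le(\nu L)^Ce^{-\B(\theta)} .
\]
\end{thm}

\begin{proof}
We choose times $m_n$ somewhat smaller than $q_n$, so that the factors $L^{2m}$ in Theorem~\ref{main:B} cause only a summable error. Put
\[
M_n=\Big\lfloor\frac{q_{n+1}}{(n+2)^2q_n}\Big\rfloor,\qquad m_0=0,\qquad m_{n+1}=m_n+M_nq_n .
\]
Then, using~\eqref{eq:cf} for the second estimate,
\begin{equation}\label{eq:mn}
m_n\le\sum_{k=1}^n\frac{q_k}{(k+1)^2}<q_n,\qquad\quad
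\sum_{n\ge0}\frac{m_n}{q_n}\le\sum_{k\ge1}\frac4{(k+1)^2}<4 .
\end{equation}
Both $|\lambda^{q_n}-1|$ and $1/(M_n+1)$ are $\preceq(n+2)^2q_n/q_{n+1}$. Apply Theorem~\ref{main:B} with $(m,q,M)=(m_n,q_n,M_n)$, take logarithms, and divide by $q_n$. With an absolute constant $C'$, we get
\[
\nu\log\frac{\rho_{m_{n+1}}}{\rho_{m_n}}\le-\frac{\log q_{n+1}}{q_n}
+\frac{C'+10\log\nu+11\log q_n+2\log(n+2)}{q_n}+\frac{2m_n}{q_n}\log L .
\]
By~\eqref{eq:cf} and~\eqref{eq:mn}, the sum over $n$ of the last two terms is $\preceq\log(\nu L)$. The left-hand side telescopes, and $\rho_{m_0}=1$. Since $\lim_m\rho_m\le\rho_{m_n}$ for every $n$, the theorem follows.
\end{proof}

\subsection{Optimality of the Brjuno condition}\label{ss:poly}
It remains to restrict a polynomial to a map in $\F(d-1,L)$, with $L$ depending only on the degree.

\begin{proof}[Proof of Theorem~\ref{main:C}]
The statement is invariant under linear conjugacy, so assume $\dist(0,\Crit f)=1$. Then $f$ lies in the compact family of polynomials $P$ given by
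\[
P(0)=0,\qquad P'(z)=\lambda\prod_{i=1}^{d-1}(1-\beta_iz),\qquad|\lambda|=1,\quad\max_i|\beta_i|=1 .
\]
Every such $P$ has degree at least $2$. So there is $R\ge1$ such that $|P|>R$ on the circle $|z|=R/2$. This condition is open in $P$. By compactness, $f$ satisfies it for some $R\le R_d$, where $R_d$ depends only on $d$.

Let $U$ be the component of $f^{-1}(\D_R)$ containing $0$. It lies in $\D_{R/2}$, it is simply connected by the maximum principle, and $f\colon U\to\D_R$ is proper. Hence
\[
\tilde f\colon R^{-1}U\to\D,\qquad\tilde f(z)=f(Rz)/R,
\]
belongs to $\F(d-1,L_d)$ with $L_d=(1+R_d)^{d-1}$.

We may assume that $f$ is linearizable. The Siegel disk $Z_f$ is exhausted by the closed invariant disks that are round in the linearizing coordinate. Suppose that one of them meets the circle $|z|=R/2$. The smallest such disk lies in $\overline\D_{R/2}$ and contains a point where $|f|>R$, contradicting its invariance. So $f(Z_f)=Z_f\subset\D_{R/2}$, and hence $Z_f\subset U$.

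It follows that $R^{-1}Z_f$ lies in every pullback disk of $\tilde f$. Theorem~\ref{thm:pl} now gives
\[
(\rho_f/R_d)^{d-1}\le\big((d-1)L_d\big)^Ce^{-\B(\theta)}.\qedhere
\]
\end{proof}

For Corollary~\ref{main:D} we need, as does~\cite{DLZ}, the lower bound of Yoccoz~\cite{Yo}: a univalent map $\D\to\C$ fixing $0$ with Brjuno rotation number $\theta$ has a linearization domain of conformal radius at least $c\,e^{-\B(\theta)}$, where $c>0$ is absolute.

\begin{proof}[Proof of Corollary~\ref{main:D}]
By Theorem~\ref{thm:key}, we may assume $\B(\theta)<\infty$. The filled Julia set is a continuum of capacity $1$ containing $0$ and $\Crit f$. So its diameter is at most $4$ and its area is at most $\pi$; see~\cite[\S5.3]{Ra}. The moduli of the critical points have product $1/d$. Hence
\[
4^{2-d}/d\le\dist(0,\Crit f)\le d^{-1/(d-1)}<1 .
\]
The first inequality shows that $\operatorname{Re}(f'/f'(0))>0$ on a disk around $0$ whose radius depends only on $d$, so $f$ is univalent there. Theorem~\ref{main:C} and Yoccoz's bound give
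\[
\frac{\B(\theta)}{d-1}-O_d(1)\le-\log\rho_f\le\B(\theta)+O_d(1).
\]

Since $\B(\theta)\ge\log2$, the additive constants can be absorbed once we know that $\sup\rho_f<1$ in each degree. Let $\rho_fw+\sum_{k\ge2}c_kw^k$ be the Riemann map onto $Z_f$. The area bound gives $\rho_f^2+\sum_{k\ge2}k|c_k|^2\le1$. If $\rho_f\to1$ along a sequence, these maps would converge to the identity locally uniformly. Then $Z_f$ would eventually contain the closed disk of radius $d^{-1/(d-1)}$, and with it a critical point. This is impossible.
\end{proof}

\appendix

\section{Interpolation at Fekete points}\label{a:interp}

\begin{intlem}\label{lem:interp}
Let $\Omega$ be a bounded simply connected domain, let $E\subset\Omega$ be a closed Jordan disk around $0$, and put $\sigma=\rad E/\rad\Omega$. For every $N\ge1$ there are distinct points $z_0,\dots,z_N\in E$ and holomorphic functions $b_j\colon\Omega\to\D$ such that $b_j(z_i)=0$ for $i\ne j$, and $|b_j(z_j)|\ge\sigma^N$.
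\end{intlem}

\begin{proof}
By conformal invariance, assume $\Omega=\D$, so that $\rad E=\sigma$. Choose $z_0,\dots,z_N\in E$ to maximize $\prod_{i<j}|z_i-z_j|/|1-\bar z_iz_j|$. These points are distinct. Put
\[
b_j(z)=\prod_{i\ne j}\frac{z-z_i}{1-\bar z_iz}.
\]
Fix $j$. By maximality, $\tau:=|b_j(z_j)|=\max_E|b_j|\in(0,1)$. We prove $\tau\ge\sigma^N$ by estimating the modulus of the annulus $\D\setminus E$ from both sides.

Consider the conformal metric equal to $|b_j'/b_j|\,|dz|$ where $|b_j|>\tau$, and to $0$ elsewhere. Every curve joining $E$ to $\partial\D$ has length at least $\log(1/\tau)$. The total area is $2\pi N\log(1/\tau)$, because $b_j\colon\D\to\D$ has degree $N$. The modulus is the extremal length of this family of curves, so
\[
\Mod(\D\setminus E)\ge\frac1{2\pi N}\log\frac1\tau .
\]

Next, let $\psi\colon\D\to\operatorname{int}E$ be a Riemann map fixing $0$. As $s\to0$, the annulus $\D\setminus\psi(\overline\D_s)$ has modulus $\frac1{2\pi}\log\frac1{\sigma s}+o(1)$. It contains the disjoint essential annuli $\D\setminus E$ and $\psi(\D\setminus\overline\D_s)$, the second of modulus $\frac1{2\pi}\log\frac1s$. The Gr\"otzsch inequality gives
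\[
\Mod(\D\setminus E)\le\frac1{2\pi}\log\frac1\sigma .
\]
Hence $\tau\ge\sigma^N$.
\end{proof}

\section{Cauchy kernels}

\begin{lem}\label{lem:kernel}
For $a,b\in\D$ with $|a-b|\le1$, and for every $N\ge1$,
\[
\|e_a\|\le4\pi,\qquad\|e_a-e_b\|\le10\pi(N+1)\,|a-b|^{N/(N+1)} .
\]
\end{lem}

\begin{proof}
The integral of $|e_a|$ over $\{|z-a|<r\}$ is $2\pi r$. Taking $r=2$ gives the first bound.

For the second, assume $t=|a-b|>0$. The disk $\{|z-a|\le2t\}$ lies in $\{|z-b|\le3t\}$, so it contributes at most $4\pi t+6\pi t$. On $\{2t<|z-a|<2\}$ we have $|e_a-e_b|\le2t/|z-a|^2$, which contributes at most $4\pi t\log(1/t)$. Thus
\[
\|e_a-e_b\|\le10\pi t\,\big(1+\log(1/t)\big).
\]
Finally, $1+\log(1/t)\le(N+1)\,t^{-1/(N+1)}$, because $e^x\ge1+x$.
\end{proof}

\begin{thebibliography}{DH93}

\bibitem[Br]{Br} A.~D. Brjuno, \emph{Analytic form of differential equations}, Trans. Moscow Math. Soc. 25 (1971), 131--288; 26 (1972), 199--239.

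\bibitem[BC04]{BC04} X.~Buff and A.~Ch\'eritat, \emph{Upper bound for the size of quadratic Siegel disks}, Invent. Math. 156 (2004), 1--24.

\bibitem[BC11]{BC11} X.~Buff and A.~Ch\'eritat, \emph{A new proof of a conjecture of Yoccoz}, Ann. Inst. Fourier 61 (2011), 319--350.

\bibitem[BCR]{BCR} X.~Buff, A.~Ch\'eritat and P.~Roesch, \emph{Biggest bounded type Siegel disks of monic polynomials include those that stick to all critical points}, arXiv:2606.24833.

\bibitem[BE]{BE} X.~Buff and A.~Epstein, \emph{A parabolic Pommerenke--Levin--Yoccoz inequality}, Fund. Math. 172 (2002), 249--289.

\bibitem[Ch]{Ch} A.~Ch\'eritat, \emph{Recherche d'ensembles de Julia de mesure de Lebesgue positive}, thesis, Universit\'e Paris-Sud, 2001.

\bibitem[Do]{Do} A.~Douady, \emph{Disques de Siegel et anneaux de Herman}, S\'eminaire Bourbaki, Ast\'erisque 152--153 (1987), 151--172.

\bibitem[DH85]{DH85} A.~Douady and J.~H. Hubbard, \emph{On the dynamics of polynomial-like mappings}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985), 287--343.

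\bibitem[DH93]{DH93} A.~Douady and J.~H. Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. 171 (1993), 263--297.

\bibitem[DLZ]{DLZ} D.~Dudko, Y.~Luo and R.~Zhang, \emph{Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials}, arXiv:2610.37468.

\bibitem[DL]{DL} D.~Dudko and M.~Lyubich, \emph{Uniform a priori bounds for neutral renormalization}, preprint, 2022.

\bibitem[Ep]{Ep} A.~Epstein, \emph{Infinitesimal Thurston rigidity and the Fatou--Shishikura inequality}, arXiv:math/9902158.

\bibitem[Ge]{Ge} L.~Geyer, \emph{Linearizability of saturated polynomials}, arXiv:1507.02666.

\bibitem[Le]{Le} G.~Levin, \emph{On an analytic approach to the Fatou conjecture}, Fund. Math. 171 (2002), 177--196.

\bibitem[LSY]{LSY} G.~Levin, M.~Sodin and P.~Yuditskii, \emph{A Ruelle operator for a real Julia set}, Comm. Math. Phys. 141 (1991), 119--132.

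\bibitem[Ma]{Ma} P.~Makienko, \emph{Remarks on Ruelle operator and invariant line field problem}, arXiv:math/0110093.

\bibitem[PM]{PM} R.~P\'erez-Marco, \emph{Sur les dynamiques holomorphes non lin\'earisables et une conjecture de V.~I. Arnold}, Ann. Sci. \'Ecole Norm. Sup. 26 (1993), 565--644.

\bibitem[Ra]{Ra} T.~Ransford, \emph{Potential theory in the complex plane}, Cambridge University Press, 1995.

\bibitem[Ru]{Ru} H.~R\"ussmann, \emph{\"Uber die Iteration analytischer Funktionen}, J. Math. Mech. 17 (1967), 523--532.

\bibitem[Ts]{Ts} M.~Tsujii, \emph{A simple proof for monotonicity of entropy in the quadratic family}, Ergodic Theory Dynam. Systems 20 (2000), 925--933.

\bibitem[Yo]{Yo} J.-C. Yoccoz, \emph{Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques}, Ast\'erisque 231 (1995), 3--88.

\end{thebibliography}

\end{document}
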